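\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\allowdisplaybreaks

\title{An Endpoint Gradient Bound for Maximal Functions\\ of Arbitrary Families of Averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The supremum of a family of convolution averages is bounded on $W^{1,p}(\R^d)$, $p>1$, whenever the kernels satisfy H\"ormander's condition. At $p=1$ the corresponding gradient bound has been treated one operator at a time, with arguments that depend on the shape of the averaging sets or on the dilation structure. We prove that H\"ormander's condition, together with the natural size bound, is sufficient at the endpoint as well, for every family of compactly supported probability kernels and in every dimension. The kernels need not be symmetric, continuous or dilates of one another, and the constant is linear in the H\"ormander constant. Nonnegativity of the kernels cannot be dropped. Finally the result is applied to the lacunary Hardy--Littlewood maximal function and to windows of unbounded eccentricity.
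\end{abstract}

\section{Introduction}\label{sec1}

Maximal functions control the pointwise behavior of averaging procedures throughout analysis and probability. A single average never increases the variation of a function. A supremum of infinitely many averages switches from one to another as the point moves, and it is a basic question how much variation this switching can create.

For $p>1$ there is a general answer. \citet{Ki} showed that the Hardy--Littlewood maximal operator is bounded on $W^{1,p}(\R^d)$, and \citet{HO} extended this to all sublinear operators that are bounded on $L^p$ and commute with translations. By the theorem of \citet{Zo}, this covers the supremum of any family of averages satisfying H\"ormander's condition. The argument fails at $p=1$, and \citet{HO} asked whether
\begin{equation}\label{HO}
\|\nabla Mf\|_1\le C\,\|\nabla f\|_1
\end{equation}
holds for the Hardy--Littlewood operator. \citet{CW} pose the same question for the dilates of a general radially decreasing kernel.

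In the literature \eqref{HO} has been studied for individual operators. On the line it is due to \citet{Ta} and \citet{AP} for the uncentered operator, to \citet{Ku} for the centered one, and to \citet{CS} for the Gauss and Poisson kernels. In higher dimensions \citet{Wdy,Wcu} proved it for the dyadic operator and for uncentered cubes. There are also results for restricted classes of functions. We refer to \citet{Lu} for the uncentered operator on radial functions, to \citet{CW} for radial characteristic functions, and to \citet{PPSS} for smooth kernels and gradients in the Hardy space. Lacunary and smooth maximal functions of positive fractional order were treated by \citet{BRS}. The closest result to ours is the bound for centered disks in the plane in the preprint \citet{OAI}.

Here we ask whether \eqref{HO}, like its counterpart for $p>1$, follows from a general hypothesis on the kernels. We show that it does for all families of compactly supported probability kernels, in all dimensions. The hypothesis is H\"ormander's condition, in a form that includes the usual size bound. The family carries no parameter in which one could differentiate, so the first-order condition at an optimal radius is not available and is not used. Kernels of unbounded support are not covered. Neither is the family of all balls, which violates H\"ormander's condition.

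The proof selects, at each point and scale, a direction in which $f$ is essentially increasing, and changes this direction as seldom as possible. Keeping a direction until it has drifted by a fixed amount is familiar from the corona decompositions of \citet{DS}. Our updating rule cumulates only the excess of a deviation over a reference value, a device that goes back to \citet{Page}. Building a bounded field by corrections at successive scales is in the spirit of \citet{Uc}. No result of these works is needed. Apart from standard facts on functions of bounded variation, the paper is self-contained.

Section \ref{sec2} fixes the notation and the assumptions on the kernels. The main results are stated in Section \ref{sec3}. Section \ref{sec4} applies them to several families and shows that nonnegativity is needed. The proofs are collected in Section \ref{sec5}.

\section{Setting and assumptions}\label{sec2}

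Let $d\ge1$, and write $B(x,r)$ for the closed Euclidean ball. For a vector measure $\mu$, $|\mu|$ is its variation measure and $\|\mu\|=|\mu|(\R^d)$. We say that a real function $f\in L^1_\loc(\R^d)$ has \emph{finite variation} if its distributional gradient $Df$ is a finite measure.

Let $\cK$ be a nonempty set of bounded Borel functions on $\R^d$, and let a radius $r_K>0$ be attached to each $K\in\cK$. We impose the following conditions, with a constant $A\ge1$:
\begin{align}
&K\ge0\ \text{ and }\ \int K=1\quad\text{for every }K\in\cK.\tag{A.1}\label{A1}\\
&K=0\ \text{ outside }B(0,r_K)\quad\text{for every }K\in\cK.\tag{A.2}\label{A2}\\
&\text{For every finite }\cF\subset\cK\text{ and every }y\in\R^d,\notag\\
&\qquad\int_{\R^d}\ \max_{K\in\cF:\ r_K\ge|y|}|K(x-y)-K(x)|\,dx\le A.\tag{A.3}\label{A3}
\end{align}
A maximum of nonnegative numbers over the empty set is taken to be zero.

Assumption \eqref{A3} is H\"ormander's condition in a form adapted to compact supports. Indeed, a kernel with $r_K<|y|$ vanishes at both $x$ and $x-y$ when $|x|>2|y|$. Hence \eqref{A2} and \eqref{A3} imply the condition of \citet{Zo},
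\begin{equation}\label{Zo}
\int_{|x|>2|y|}\max_{K\in\cF}|K(x-y)-K(x)|\,dx\le A .
\end{equation}
Conversely, \eqref{Zo} and the size bound $K\le Ar_K^{-d}$ give \eqref{A3} with a dimensional multiple of $A$, because the integrand in \eqref{A3} is then at most $2A|y|^{-d}$ on $B(0,2|y|)$. This size bound is not among our assumptions, and the kernels may be concentrated on very small parts of $B(0,r_K)$.

\section{The maximal operator and main results}\label{sec3}

For real $f\in L^1_\loc(\R^d)$ we define
\[
M_\cK f(x)=\sup_{K\in\cK}K*f(x).
\]
No absolute value is taken. Since $|D|f||\le|Df|$, the results below also hold for $\sup_K K*|f|$.

\begin{theorem}\label{Th1}
Assume that \eqref{A1}--\eqref{A3} hold. If $f$ has finite variation, then $M_\cK f$ is locally integrable and
\[
\|DM_\cK f\|\le C_d\,A\,\|Df\|,
\]
where $C_d$ depends only on $d$.
\end{theorem}

The next theorem shows that the supremum creates no singular part.

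\begin{theorem}\label{Th2}
Assume that \eqref{A1}--\eqref{A3} hold and that $f$ has finite variation. Then for every Borel set $S$ of Lebesgue measure zero,
\[
|DM_\cK f|(S)\le C_d\,A\,|Df|(S).
\]
In particular, if $f\in W^{1,1}_\loc(\R^d)$ and $\nabla f\in L^1$, then $M_\cK f\in W^{1,1}_\loc(\R^d)$ and
\[
\|\nabla M_\cK f\|_1\le C_d\,A\,\|\nabla f\|_1 .
\]
\end{theorem}

The assumptions are inherited by subfamilies, so both bounds hold uniformly over all subfamilies of $\cK$. For $L^p$ estimates such uniformity is automatic. For the variation it is not, since removing kernels can expose oscillations that were hidden under the supremum.

\section{Examples and an application to lacunary averages}\label{sec4}

We first consider averages over sets, then continuous kernels, and finally a family with kernels of both signs.

\subsection{Averages over sets}

\begin{corollary}\label{C1}
Let $W_k\subset B(0,R_k)$ be countably many Borel sets of positive measure and finite perimeter, and put $s_k=|W_k|/\operatorname{Per}(W_k)$. If
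\begin{equation}\label{win}
\sup_{s>0}\ \sum_{k:\ R_k\ge s}\min\{2,\,s/s_k\}\le A,
\end{equation}
then the conclusions of Theorems \ref{Th1} and \ref{Th2} hold for
\[
Mf(x)=\sup_k\frac1{|W_k|}\int_{x+W_k}f(y)\,dy .
\]
\end{corollary}

For the dilates $W_k=2^kW$, $k\in\Z$, of a fixed set, the sum in \eqref{win} is bounded by a geometric series. Taking a ball for $W$, we obtain \eqref{HO} for the centered lacunary Hardy--Littlewood operator in every dimension.

Condition \eqref{win} also holds, with $A=3$, for every sequence $W_1,W_2,\ldots$ with $R_{k+1}\le s_k/2$. To see this, note that $s_k\le R_k$ by the divergence theorem applied to the field $x$. If $k_0$ is the last index with $R_{k_0}\ge s$, then $s_k\ge2^{k_0-k}s$ for $k<k_0$, so the sum is at most $2+1$. Such windows can be thin plates with arbitrary orientations and unbounded eccentricity. They can also be small balls approaching the origin tangentially, as in \citet{NS}.

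Denser sets of radii cost only a logarithm.

\begin{corollary}\label{C2}
Let $\mathcal R\subset(0,\infty)$ be nonempty and contain at most $N$ points of each interval $(2^{k-1},2^k]$. Then the conclusions of Theorems \ref{Th1} and \ref{Th2} hold, with $A=C_d(1+\log N)$, for the supremum of the averages over $B(x,r)$, $r\in\mathcal R$.
\end{corollary}

\subsection{Continuous kernels}

For kernels with a common Dini modulus there is no restriction on the scales or on the number of shapes.

\begin{corollary}\label{C3}
Let $w\ge0$ be nondecreasing on $[0,1]$ with $\int_0^1w(t)\,dt/t<\infty$. Let $\cK$ be any nonempty set of functions $r^{-d}\varphi(\cdot/r)$, where $r>0$ and $\varphi$ is a probability density supported in $B(0,1)$ with $|\varphi(x)-\varphi(x')|\le w(|x-x'|)$ for $|x-x'|\le1$. Then the conclusions of Theorems \ref{Th1} and \ref{Th2} hold with
\[
A=C_d\Big(1+w(1)+\int_0^1w(t)\,\frac{dt}t\Big).
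\]
\end{corollary}

This includes the grand maximal function formed with all such kernels. It also includes the dilates of one such kernel along any set of scales.

\subsection{The role of nonnegativity}

Let $d=1$. Choose a smooth function $Q$ that vanishes on $(-\infty,-1]$, equals $1$ on $[0,1/2]\cup[1,\infty)$, and satisfies $Q(3/4)=2$. The kernels $K_k(x)=2^kQ'(2^kx)$, $k\ge2$, have integral one. They satisfy \eqref{A2} and \eqref{A3} with radii $2^{-k}$, but they change sign. For $f=\one_{[0,1]}$ and $0<x<1/4$ we have $K_k*f(x)=Q(2^kx)$. The supremum over $k$ is continuous on $(0,1/4)$. For every $m\ge3$ it equals $1$ at $2^{-m}$ and is at least $2$ at $\frac34\,2^{-m}$. Its variation is therefore infinite.

\section{Proofs}\label{sec5}

Throughout, $C$ denotes a constant that depends only on $d$. For a vector field, $|\nabla\psi|$ is the Hilbert--Schmidt norm of its derivative. We use the following standard facts (cf.\ \citet{AFP}, Chapter 3):
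\begin{itemize}
\item The variation on an open set is lower semicontinuous under $L^1_\loc$ convergence.
\item $|D\max\{f,g\}|\le|Df|+|Dg|$.
\item The Poincar\'e inequality holds on balls.
\item If $f$ has finite variation, then $\|f-c\|_{d'}\le C\|Df\|$ for some constant $c$. Here $d'=d/(d-1)$, and $d'=\infty$ for $d=1$.
\end{itemize}

\subsection{Proof of Theorem \ref{Th1}}

The main work is the case of a finite family $\cF\subset\cK$ and $f\in C_c^\infty(\R^d)$, which we assume until the last step. Put
\[
\nu=\nabla f,\qquad V=\|\nu\|_1,\qquad u=M_\cF f .
\]
In Lemma \ref{L2} we construct slowly changing fields $\psi_j$ that follow the direction of $\nu$ at the $j$th scale. Lemmas \ref{L3} and \ref{L4} show that, up to an integrable error, every average $K*\nu$ at that scale lies in a narrow cone around $\psi_j$. For each coordinate direction we then form the maximum of those averages that increase in this direction. This maximum is almost monotone and has compact support, which bounds its derivative in $L^1$.

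Let $\Lambda\ge10$ be a number depending only on $d$, to be fixed in Lemma \ref{L2}. Until then the constants $C$ do not depend on $\Lambda$. Put $r_j=\Lambda^j$, and define the \emph{level} $j(K)$ of a kernel by $r_{j(K)-1}<r_K\le r_{j(K)}$. The assumptions and the assertion are invariant under dilations, so we may assume that all levels of $\cF$ lie in $\{1,\ldots,J\}$.

Let $n_j$ be the uniform probability density on $B(0,r_j)$. Let $\phi_j$ be the density of $\sum_{k\le j}r_k\xi_k$, where the $\xi_k$, $k\in\Z$, are independent and uniform on $B(0,1)$. Then $\phi_j=n_j*\phi_{j-1}$, $\phi_j$ vanishes outside $B(0,2r_j)$, and
\begin{equation}\label{phi}
\|\phi_j(\cdot-y)-\phi_j\|_1\le\|n_j(\cdot-y)-n_j\|_1\le C|y|/r_j .
\end{equation}
Put $f_j=\phi_j*f$ and $\nu_j=\nabla f_j$. Let $e_j=\nu_j/|\nu_j|$, with a fixed unit vector as its value where $\nu_j=0$. Since $\nu_{j+1}=n_{j+1}*\nu_j$, the function $n_{j+1}*|\nu_j|-|\nu_{j+1}|$ is nonnegative. Its integral is
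\[
g_j=\|\nu_j\|_1-\|\nu_{j+1}\|_1 .
\]
With $\Gamma_j=\sum_{l<j}(r_{l+1}/r_j)^{1/2}g_l$, telescoping gives
\begin{equation}\label{gaps}
\sum_{j\in\Z}g_j\le V,\qquad\sum_{j\in\Z}\Gamma_j\le2V .
\end{equation}
Define $a_j\ge0$ by
\[
a_j(z)^2=\int n_{j+1}(y-z)\,|e_{j+1}(y)-e_j(z)|^2\,dy .
\]
Then $a_j\le2$. Since $|e-e'|^2=2-2e\cdot e'$ for unit vectors,
\begin{equation}\label{aj}
\int a_j^2\,|\nu_j|=2\|\nu_j\|_1-2\int e_{j+1}\cdot\nu_{j+1}=2g_j .
\end{equation}
Finally, for a bounded continuous function $G\ge0$ we write $G^{[s]}(z)=\max_{B(z,s)}G$.

\begin{lemma}\label{L1}
Let $G\ge0$ be bounded and continuous, and let $k\le j$. Then
\begin{equation}\label{L1a}
\int G\,|\nu_k|\le\int G^{[2r_j]}\,|\nu_j|+\|G\|_\infty\sum_{l=k}^{j-1}g_l,
\end{equation}
and for $|y|\le2r_k$,
\begin{equation}\label{L1b}
\int G(x)\,|f(x+y)-f(x)|\,dx\le6r_k\int G^{[5r_j]}\,|\nu_j|+6\|G\|_\infty(r_kr_j)^{1/2}\,\Gamma_j .
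\end{equation}
\end{lemma}

\begin{proof}
We have
\[
\int G|\nu_k|\le\int G^{[r_{k+1}]}\,(n_{k+1}*|\nu_k|)\le\int G^{[r_{k+1}]}|\nu_{k+1}|+\|G\|_\infty\,g_k .
\]
Iteration gives \eqref{L1a}, because $r_{k+1}+\dots+r_j\le2r_j$.

For \eqref{L1b} we use $f-f_k=\sum_{m<k}(f_m-f_{m+1})$ at the points $x$ and $x+y$, together with
\begin{align*}
|f_{m+1}(x)-f_m(x)|&\le r_{m+1}\int_0^1\!\!\int n_{m+1}(v)\,|\nu_m(x+tv)|\,dv\,dt,\\
|f_k(x+y)-f_k(x)|&\le2r_k\int_0^1|\nu_k(x+ty)|\,dt .
\end{align*}
All translations that occur have length at most $3r_k$. The left-hand side of \eqref{L1b} is therefore at most
\[
2\sum_{m\le k}r_{\min\{m+1,k\}}\int G^{[3r_k]}\,|\nu_m| .
\]
Apply \eqref{L1a} to each term. The total coefficient of $\int G^{[5r_j]}|\nu_j|$ is at most $6r_k$. For $l<j$, the total coefficient of $\|G\|_\infty g_l$ is at most $6r_{\min\{l+1,k\}}\le6(r_kr_{l+1})^{1/2}$.
\end{proof}

From now on the reference value is fixed as
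\[
\eta=\frac1{64\sqrt d}.
\]

\begin{lemma}\label{L2}
If $\Lambda$ is large enough in terms of $d$, then there are $C^1$ vector fields $\psi_1,\ldots,\psi_J$ with $|\psi_j|\le1$ and $|\nabla\psi_j|\le\eta/(2r_j)$ such that
\begin{align}
\sum_{j=1}^J\int_{\{|e_j-\psi_j|>3\eta\}}|\nu_j|&\le CV,\label{L2a}\\
\sum_{j=1}^J\ \sup_{|y|\le r_j}\int|\nabla\psi_j(x)|\,|f(x+y)-f(x)|\,dx&\le CV.\label{L2b}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: the recursion.} Fix a smooth probability density $\beta$ supported in $B(0,1/2)$. Put $\beta_j=r_{j+1}^{-d}\beta(\cdot/r_{j+1})$ and $E_j=\beta_j*e_{j+1}$. Then $E_j$ is smooth and $|E_j|\le1$. If $|x-z|\le5r_j$, then $|x-z|\le r_{j+1}/2$, and hence for all $y$
\[
\beta_j(x-y)+r_{j+1}|\nabla\beta_j(x-y)|\le C\,n_{j+1}(y-z).
\]
Subtracting the constant $e_j(z)$ from $e_{j+1}$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{E}
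|E_j(x)-e_j(z)|+r_{j+1}|\nabla E_j(x)|\le C\,a_j(z)\qquad\text{for }|x-z|\le5r_j .
\end{equation}
In particular $|\nabla E_j|\le C/r_{j+1}$.

Start with $\psi_J=0$, and for $j=J,\ldots,1$ define
\[
t_j=(|E_j-\psi_j|-\eta)_+,\qquad\Delta_j=\tfrac14\,t_j^2\,(E_j-\psi_j),\qquad\psi_{j-1}=\psi_j+\Delta_j .
\]
If $|\psi_j|\le1$, then $t_j\le2$ and $\psi_{j-1}$ is a convex combination of $\psi_j$ and $E_j$. Hence $|\psi_j|\le1$ for $0\le j\le J$. The map $v\mapsto\frac14(|v|-\eta)_+^2v$ is $C^1$, and for $|v|\le2$ its derivative has operator norm at most $2(|v|-\eta)_+$. So all the fields are $C^1$ and
\begin{equation}\label{dD}
|\nabla\Delta_j|\le2t_j\,(|\nabla E_j|+|\nabla\psi_j|).
\end{equation}
This gives $\|\nabla\psi_{j-1}\|_\infty\le5\|\nabla\psi_j\|_\infty+C/r_{j+1}$. Since $\Lambda\ge10$, induction yields
\begin{equation}\label{lip}
\|\nabla\psi_j\|_\infty\le C/r_{j+2},\qquad\|\nabla\Delta_j\|_\infty\le C/r_{j+1}.
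\end{equation}
For large $\Lambda$ the first bound implies $|\nabla\psi_j|\le\eta/(2r_j)$.

Put $G_j=r_{j+1}|\nabla\Delta_j|$, so that $G_j\le C$, and let
\[
P_j=\int G_j^{[5r_j]}\,|\nu_j|,\qquad T_j=\int t_j^2\,|\nu_j|,\qquad P=\sum_{j=1}^JP_j,\qquad T=\sum_{j=1}^JT_j .
\]
These quantities are finite. We will show that $P+T\le CV$.

\emph{Step 2: a bound for $P$.} Let $q_j=r_{j+1}|\nabla\psi_j|^{[5r_j]}$. By \eqref{lip}, $q_j\le C/\Lambda$. By \eqref{E}, on the ball $B(z,5r_j)$ we have
\[
r_{j+1}(|\nabla E_j|+|\nabla\psi_j|)\le Ca_j(z)+q_j(z),\qquad\text{and hence}\qquad t_j\le t_j(z)+Ca_j(z)+q_j(z).
\]
Now \eqref{dD} gives $G_j^{[5r_j]}\le C(t_j^2+a_j^2+q_j^2)$. With \eqref{aj} we obtain
\begin{equation}\label{Pj}
P_j\le C(T_j+g_j)+\frac C\Lambda\int q_j\,|\nu_j| .
\end{equation}
Since $\psi_j=\sum_{j<i\le J}\Delta_i$, we have $q_j\le\sum_{j<i\le J}\Lambda^{j-i}G_i^{[5r_j]}$. For $i>j$ we have $5r_j+2r_i\le5r_i$, so \eqref{L1a} gives
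\[
\int q_j\,|\nu_j|\le\sum_{j<i\le J}\Lambda^{j-i}\Big(P_i+C\sum_{l=j}^{i-1}g_l\Big).
\]
Here $\sum_{j<i}\Lambda^{j-i}\le1$ for each $i$, and $\sum_{j\le l<i}\Lambda^{j-i}=\sum_{n\ge1}n\Lambda^{-n}\le1$ for each $l$. Summing \eqref{Pj} and using \eqref{gaps}, we find
\begin{equation}\label{P}
P\le C(T+V)+\frac C\Lambda\,P .
\end{equation}

\emph{Step 3: a bound for $T$.} We claim that, pointwise,
\begin{equation}\label{gain}
\Delta_j\cdot e_j\ge\frac{\eta^2}{64}\,t_j^2-C\,a_j^2 .
\end{equation}
This is clear where $t_j=0$. Where $|E_j-e_j|>\eta^2/16$, \eqref{E} bounds $a_j$ from below by a dimensional constant, and \eqref{gain} follows from $|\Delta_j|\le2$ and $t_j\le2$. At the remaining points $|e_j-\psi_j|\ge\eta/2$. Since $|\psi_j|\le1=|e_j|$, we then have
\[
(E_j-\psi_j)\cdot e_j\ge1-\psi_j\cdot e_j-\frac{\eta^2}{16}\ge\frac12|e_j-\psi_j|^2-\frac{\eta^2}{16}\ge\frac{\eta^2}{16},
\]
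which proves \eqref{gain}.

Multiplying \eqref{gain} by $|\nu_j|$ and integrating gives
\[
\frac{\eta^2}{64}\,T_j\le\int\Delta_j\cdot\nu_j+Cg_j=\int\Delta_j\cdot\nu-\int(f_j-f)\operatorname{div}\Delta_j+Cg_j .
\]
The function $f_j-f$ is an average of the differences $f(\cdot+y)-f$ with $|y|\le2r_j$. By \eqref{L1b} with $k=j$,
\[
\int|f_j-f|\,|\operatorname{div}\Delta_j|\le\frac C{r_{j+1}}\int G_j\,|f_j-f|\le\frac C\Lambda\,(P_j+\Gamma_j).
\]
The first terms telescope:
\[
\sum_{j=1}^J\int\Delta_j\cdot\nu=\int\psi_0\cdot\nu\le V .
\]
Hence $T\le CV+CP/\Lambda$. Inserting this in \eqref{P} gives $P\le CV+CP/\Lambda$. We now fix $\Lambda$ so large that the last term can be absorbed, and obtain $P+T\le CV$.

\emph{Step 4: conclusion.} If $|e_j-\psi_j|>3\eta$, then $|E_j-e_j|>\eta$ or $t_j>\eta$. By \eqref{E} and \eqref{aj}, the $j$th term of \eqref{L2a} is thus at most $C(g_j+T_j)$. This proves \eqref{L2a}. For $|y|\le r_j$, we apply \eqref{L1b} to $G_i$ with the pair of indices $j\le i$ and get
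\[
\int|\nabla\psi_j|\,|f(\cdot+y)-f|\le\sum_{j<i\le J}\frac C{r_{i+1}}\big(r_jP_i+(r_jr_i)^{1/2}\Gamma_i\big).
\]
The sum over $j$ is at most $C\sum_{i=1}^J(P_i+\Gamma_i)\le CV$, which is \eqref{L2b}.
\end{proof}

The next lemma removes the part of $\nu$ that cancels at short range. For a finite $\R^d$-valued measure $\pi$ on $\R^d\times\R^d$, define the vector measure $b(\pi)$ on $\R^d$ by
\[
\int\zeta\,db(\pi)=\int\big(\zeta(z)-\zeta(z')\big)\,d\pi(z,z')
\]
for bounded Borel functions $\zeta$.

\begin{lemma}\label{L3}
There are vector measures $\pi_0,\ldots,\pi_J$, with $\pi_k$ carried by $\{|z-z'|\le4r_k\}$ and $\sum_k\|\pi_k\|\le CV$, that have the following property. For $1\le j\le J$ the measure
\begin{equation}\label{dec}
\rho_j=\nu\,dx-\sum_{k=0}^jb(\pi_k)
\end{equation}
has finite support, and the directions $\sigma_j(z)=\rho_j(\{z\})/|\rho_j(\{z\})|$ of its atoms satisfy
\begin{equation}\label{align}
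|\sigma_j(z)-\sigma_j(z')|\le\eta/4\qquad\text{whenever }|z-z'|\le4r_j .
\end{equation}
\end{lemma}

\begin{proof}
Partition $\R^d$ into congruent cubes of diameter $r_0$, and let $\hat z$ be the center of the cube containing $z$. Let $\pi_0$ be the image of $\nu\,dx$ under $z\mapsto(z,\hat z)$. Then $\rho_0=\nu\,dx-b(\pi_0)$ is the image of $\nu\,dx$ under $z\mapsto\hat z$. It is carried by a finite set $X$, and $\|\pi_0\|\le V$, $\|\rho_0\|\le V$.

Given $\rho_{j-1}$, choose $\pi_j$ to minimize
\[
\|\rho_{j-1}-b(\pi)\|+\frac\eta4\,\|\pi\|
\]
over the measures $\pi$ carried by $\{(z,z')\in X^2:|z-z'|\le4r_j\}$. A minimizer exists, since this is a continuous coercive function on a finite-dimensional space. Put $\rho_j=\rho_{j-1}-b(\pi_j)$. Comparison with $\pi=0$ gives $\frac\eta4\|\pi_j\|\le\|\rho_{j-1}\|-\|\rho_j\|$. Hence $\sum_k\|\pi_k\|\le(1+4/\eta)V$.

Let $z\ne z'$ be atoms of $\rho_j$ with $|z-z'|\le4r_j$, and let $v$ be a unit vector. Adding the mass $sv$ at $(z,z')$ to $\pi_j$ changes the objective by at most
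\[
-s\,v\cdot(\sigma_j(z)-\sigma_j(z'))+s\eta/4+o(s)\qquad(s\downarrow0).
\]
This change is nonnegative for every $v$, which proves \eqref{align}.
\end{proof}

We record two consequences of \eqref{A3}. A vector $y$ with $|y|\le4r_k$ is a sum of $\lceil4\Lambda\rceil$ equal vectors of length at most $r_{k-1}$. By the triangle inequality,
\begin{equation}\label{K1}
\int\max_{K\in\cF:\ j(K)\ge k}|K(x-y)-K(x)|\,dx\le CA\qquad\text{for }|y|\le4r_k .
\end{equation}
Let $\Phi_j$ be the maximum of the kernels in $\cF$ of level $j$. It vanishes outside $B(0,r_j)$. If $|y|=3r_j$ and $j(K)=j$, then $K$ and $K(\cdot-y)$ have disjoint supports, so $K\le|K(\cdot-y)-K|$. Thus \eqref{K1} gives
\begin{equation}\label{K2}
\int\Phi_j\le CA .
\end{equation}

\begin{lemma}\label{L4}
There is a function $H\ge0$ with $\|H\|_1\le CAV$ such that the following holds. For every $x\in\R^d$ and every $K\in\cF$, with $j=j(K)$, there is a number $m=m(x,K)\ge0$ with
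\begin{equation}\label{cone}
|K*\nu(x)-m\,\psi_j(x)|\le6\eta\,m+H(x),
\end{equation}
and $|\psi_j(x)|\ge1-6\eta$ if $m>0$.
\end{lemma}

\begin{proof}
Call an atom $z$ of $\rho_j$ \emph{bad} if $|\sigma_j(z)-\psi_j(z)|>5\eta$, and \emph{good} otherwise. Write $\rho_j=\rho_j^{\rm g}+\rho_j^{\rm b}$ accordingly. We first show that
\begin{equation}\label{bad}
\sum_{j=1}^J\|\rho_j^{\rm b}\|\le CV .
\end{equation}
Put $\mu_j=\phi_j*|\rho_j|$ and $\varepsilon_j=\nu_j-\phi_j*\rho_j$. By \eqref{dec} and \eqref{phi},
\begin{equation}\label{eps}
\sum_{j=1}^J\|\varepsilon_j\|_1\le C\sum_{j=1}^J\sum_{k=0}^j\frac{r_k}{r_j}\,\|\pi_k\|\le CV .
\end{equation}
Let $x$ lie within distance $2r_j$ of a bad atom $z$, and suppose that $|\varepsilon_j(x)|<\frac\eta4\mu_j(x)$. Every atom contributing to $\phi_j*\rho_j(x)$ is within distance $4r_j$ of $z$. By \eqref{align},
\[
|\nu_j(x)-\mu_j(x)\sigma_j(z)|\le\frac\eta2\,\mu_j(x).
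\]
Consequently $|\nu_j(x)|\ge\mu_j(x)/2$ and $|e_j(x)-\sigma_j(z)|\le\eta$. Also $|\psi_j(x)-\psi_j(z)|\le\eta$ by Lemma \ref{L2}, and so $|e_j(x)-\psi_j(x)|>3\eta$. At every point within distance $2r_j$ of a bad atom we therefore have
\[
\mu_j\le\frac4\eta\,|\varepsilon_j|+2|\nu_j|\,\one_{\{|e_j-\psi_j|>3\eta\}} .
\]
The integral of $\mu_j$ over the set of these points is at least $\|\rho_j^{\rm b}\|$. Now \eqref{bad} follows from \eqref{eps} and \eqref{L2a}.

Define
\[
H(x)=\sum_{j=1}^J\Phi_j*|\rho_j^{\rm b}|(x)+\sum_{k=0}^J\int\max_{K\in\cF:\ j(K)\ge k}|K(x-z)-K(x-z')|\,d|\pi_k|(z,z').
\]
By \eqref{K1}, \eqref{K2}, \eqref{bad} and Lemma \ref{L3}, $\|H\|_1\le CAV$. If $K$ has level $j$, then \eqref{dec} gives $|K*\nu-K*\rho_j^{\rm g}|\le H$. Put $m=K*|\rho_j^{\rm g}|(x)$. Every good atom $z$ with $K(x-z)>0$ satisfies $|x-z|\le r_j$, and hence $|\sigma_j(z)-\psi_j(x)|\le6\eta$. Since $K\ge0$, this gives $|K*\rho_j^{\rm g}(x)-m\psi_j(x)|\le6\eta m$, and \eqref{cone} follows. If $m>0$, then such an atom exists, and so $|\psi_j(x)|\ge1-6\eta$.
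\end{proof}

\subsubsection*{Proof of Theorem \ref{Th1}}

\emph{Step 1: almost monotone minorants of $u$.} Put $\kappa=d^{-1/2}$, so that $6\eta\le\kappa/8$. Let $\Theta$ be the continuous function that equals $0$ on $(-\infty,\kappa/4]$, equals $1$ on $[\kappa/2,\infty)$, and is affine in between. Choose a kernel $K_0\in\cF$ of minimal level and put $u_0=K_0*f$. Then $u_0\le u$ and $\|\nabla u_0\|_1\le V$.

Let $\Omega$ consist of the coordinate unit vectors and their negatives. For $\omega\in\Omega$ define
\[
\theta_j^\omega=\Theta(\omega\cdot\psi_j),\qquad Z^\omega=\max_{K\in\cF}\Big(u_0+\theta^\omega_{j(K)}\,(K*f-u_0)\Big).
\]
Each function in this maximum is Lipschitz, has compact support, and is at most $u$. The same is therefore true of $Z^\omega$. Let
\[
H'=\frac4\kappa\sum_{j=1}^J|\nabla\psi_j|\max_{K\in\cF:\ j(K)=j}|K*f-u_0| .
\]
The maximum in the $j$th term is at most $\int(\Phi_j+K_0)(y)\,|f(\cdot-y)-f|\,dy$. If level $j$ occurs in $\cF$, then $\Phi_j+K_0$ vanishes outside $B(0,r_j)$. Hence \eqref{K2} and \eqref{L2b} give $\|H'\|_1\le CAV$.

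At almost every $x$, the gradient of $Z^\omega$ equals that of a function attaining the maximum. If this function belongs to the kernel $K$ of level $j$, then at $x$
\[
\partial_\omega Z^\omega=(1-\theta_j^\omega)\,\partial_\omega u_0+\theta_j^\omega\;\omega\cdot(K*\nu)+(K*f-u_0)\,\partial_\omega\theta_j^\omega .
\]
Where $\theta_j^\omega>0$ we have $\omega\cdot\psi_j>\kappa/4\ge6\eta$, and \eqref{cone} gives $\omega\cdot(K*\nu)\ge-H$. Thus
\[
\partial_\omega Z^\omega\ge-|\nabla u_0|-H-H'\qquad\text{a.e.}
\]
Since $Z^\omega$ has compact support, $\int\partial_\omega Z^\omega=0$. It follows that
\begin{equation}\label{Z}
\int|\partial_\omega Z^\omega|=2\int(\partial_\omega Z^\omega)_-\le CAV .
\end{equation}

\emph{Step 2: the gradient of $u$.} Let $x$ be a point at which $u$ and all the $Z^\omega$ are differentiable. Choose $K\in\cF$ with $u(x)=K*f(x)$, and put $j=j(K)$ and $m=m(x,K)$. Then $\nabla u(x)=K*\nu(x)$. If $m=0$, \eqref{cone} gives $|\nabla u(x)|\le H(x)$.

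If $m>0$, then $|\psi_j(x)|\ge7/8$, so $\omega\cdot\psi_j(x)\ge7\kappa/8$ for some $\omega\in\Omega$. For this $\omega$ we have $\theta_j^\omega(x)=1$ and hence $Z^\omega(x)=u(x)$. As $Z^\omega\le u$ everywhere, $\nabla Z^\omega(x)=\nabla u(x)$. By \eqref{cone},
\[
\partial_\omega Z^\omega(x)\ge\frac{3\kappa}4\,m-H(x),\qquad|\nabla u(x)|\le2m+H(x).
\]
In both cases
\[
|\nabla u(x)|\le3\sqrt d\,\sum_{\omega\in\Omega}|\partial_\omega Z^\omega(x)|+4\sqrt d\,H(x).
\]
Together with \eqref{Z} and Lemma \ref{L4} this proves
\begin{equation}\label{fin}
\|\nabla M_\cF f\|_1\le CA\,\|\nabla f\|_1
\end{equation}
for finite $\cF\subset\cK$ and $f\in C_c^\infty(\R^d)$.

\emph{Step 3: general $f$ and $\cK$.} Let $f$ have finite variation, and let $\cF$ still be finite. If $f$ has compact support, then mollification and lower semicontinuity turn \eqref{fin} into $\|DM_\cF f\|\le CA\|Df\|$, because $M_\cF$ is continuous on $L^1$.

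In general, for $x_0\in\R^d$ and $s>0$ put
\begin{equation}\label{loc}
f_{x_0,s}=\chi\Big(\frac{\cdot-x_0}s\Big)\,(f-c_{x_0,s}).
\end{equation}
Here $\chi$ is a fixed smooth cutoff that equals $1$ on $B(0,2)$ and vanishes outside $B(0,3)$, and $c_{x_0,s}$ is the mean of $f$ over $B(x_0,3s)$. By the Poincar\'e inequality,
\begin{equation}\label{poin}
\|Df_{x_0,s}\|\le C\,|Df|(B(x_0,3s)).
\end{equation}
If $s\ge r_K$ for all $K\in\cF$, then $M_\cF f=M_\cF f_{0,s}+c_{0,s}$ on $B(0,s)$. Letting $s\to\infty$, we obtain $\|DM_\cF f\|\le CA\|Df\|$.

Finally, each $K*f$ is continuous. By Lindel\"of's theorem, applied to the open sets $\{K*f>\lambda\}$ with rational $\lambda$, there are finite sets $\cF_1\subset\cF_2\subset\dots\subset\cK$ with $M_{\cF_n}f\uparrow M_\cK f$ pointwise. After subtracting a constant we may assume $f\in L^{d'}$. Then $M_{\cF_n}f\in L^{d'}$, and these functions are bounded in $L^{d'}$ uniformly in $n$. This is trivial for $d=1$, and for $d\ge2$ it follows from the Sobolev inequality and the bound just proved. By monotone convergence, $M_\cK f$ is locally integrable and $M_{\cF_n}f\to M_\cK f$ in $L^1_\loc$. Lower semicontinuity completes the proof.\hfill$\square$

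\subsection{Proof of Theorem \ref{Th2}}

As in the last step, we may replace $\cK$ by a countable subfamily that gives the same function $M_\cK f$. By inner regularity we may assume that $S$ is compact. Fix $s>0$. Let $M'$ and $M''$ be the maximal operators formed with the kernels of radius $r_K>s$ and $r_K\le s$, respectively, omitting an empty family. Theorem \ref{Th1} applies to both, and
\[
|DM_\cK f|\le|DM'f|+|DM''f| .
\]

Let $\Phi=\sup_{r_K>s}K$. We average the inequality $K(x)\le K(x-y)+|K(x-y)-K(x)|$ over $y\in B(0,s)$, take the supremum over $K$, and use \eqref{A1} and \eqref{A3}. This shows that the integral of $\Phi$ over any ball of radius $s$ is at most $1+A$. Hence $\Phi*|Df|$ is locally integrable. It dominates the gradient of every finite maximum of the functions $K*f$ with $r_K>s$. By lower semicontinuity $|DM'f|\le(\Phi*|Df|)\,dx$, and so $|DM'f|(S)=0$.

Let $\{x_i\}$ be a maximal subset of $S$ with mutual distances at least $s$. The open balls of radius $s$ around the $x_i$ cover $S$, and the balls $B(x_i,3s)$ have overlap at most $C$. With the notation \eqref{loc}, $M''f=M''f_{x_i,s}+c_{x_i,s}$ on $B(x_i,s)$. Theorem \ref{Th1} and \eqref{poin} give
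\[
|DM''f|(S)\le CA\sum_i|Df|(B(x_i,3s))\le CA\,|Df|\big(S+B(0,3s)\big).
\]
Letting $s\downarrow0$ proves the first assertion. If $Df$ is absolutely continuous, then so is $DM_\cK f$, and the second assertion follows from Theorem \ref{Th1}.\hfill$\square$

\subsection{Proofs of Corollaries \ref{C1}--\ref{C3}}

In each case only \eqref{A3} has to be checked. For a set $W$ of finite perimeter we have $\|\one_W(\cdot-y)-\one_W\|_1\le|y|\operatorname{Per}(W)$.

For Corollary \ref{C1}, take $K_k=\one_{-W_k}/|W_k|$ with radius $R_k$. Then $\|K_k(\cdot-y)-K_k\|_1\le\min\{2,|y|/s_k\}$. Bounding the maximum in \eqref{A3} by the sum gives the claim.

For Corollary \ref{C2}, consider the radii in $(2^{k-1},2^k]$. The corresponding kernels have a common majorant of integral $2^d$, and there are at most $N$ of them. Their contribution to \eqref{A3} is therefore at most $C\min\{1,N|y|2^{-k}\}$. The sum over all $k$ with $2^k\ge|y|$ is at most $C(1+\log N)$.

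For Corollary \ref{C3}, let $K=r^{-d}\varphi(\cdot/r)$ with $r_K=r\ge|y|>0$. The difference $K(x-y)-K(x)$ vanishes unless $r\ge|x|/2$. Its absolute value is therefore at most $s^{-d}w(|y|/s)$, where $s=\max\{|y|,|x|/2\}$. The integral of this bound in $x$ is at most $C\big(w(1)+\int_0^1w(t)\,dt/t\big)$.\hfill$\square$

\end{document}
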